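\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Signed quasi-linear functionals on $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quasi-linearity problem of Bunce and Wright: must a bounded
functional on a $C^*$-algebra be linear if it is linear on all abelian
subalgebras? We solve it for unital $C^*$-algebras without irreducible
representations of dimension one or two, assuming neither positivity nor
continuity. Starting from the Gleason theorem for signed measures, we show that
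every such functional is a linear functional plus a difference of two
$2$-quasitraces. Hence, if the algebra is also exact, all bounded quasi-linear
maps from it into Banach spaces are linear.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital $C^*$-algebra with self-adjoint part $A_{sa}$. A map $\mu$
from $A_{sa}$ into a Banach space is \emph{quasi-linear} if it is real-linear on
the self-adjoint part of each abelian $C^*$-subalgebra and
$\|\mu\|=\sup\{\|\mu(x)\|:\|x\|\le1\}$ is finite. A real-valued quasi-linear map
is a \emph{quasi-linear functional}. It is a \emph{quasitrace} if
$\mu(x^*x)=\mu(xx^*)\ge0$ for all $x\in A$, and a \emph{$2$-quasitrace} if it
extends from the upper left corner to a quasitrace on $M_2(A)$. We do not
normalize quasitraces. The \emph{quasi-linearity problem} \cite{BW96} asks when
quasi-linear functionals are linear.

For positive functionals the question goes back to Mackey, Gleason \cite{Gl} and
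Aarnes \cite{Aa}. On von Neumann algebras without a type $I_2$ summand the
positive case was settled by Christensen \cite{Ch} and Yeadon \cite{Ye}. The
signed case is the one needed for vector-valued maps, and it does not reduce to
the positive case, because no Jordan decomposition is known in advance. It was
settled for the same algebras by Bunce and Wright \cite{BW92}. In \cite{BW96} they
turned to $C^*$-algebras with no quotient $M_2(\mathbb C)$, and proved that a
quasi-linear functional is linear if and only if it is uniformly weakly continuous
on the unit ball. Without a continuity assumption, linearity was obtained by
Hamhalter \cite{Ham} for $AW^*$-algebras of type $I_n$, $n\ge3$, and by Gow
\cite{Gow} for properly infinite $AW^*$-algebras. Haagerup \cite{Haa} proved that
$2$-quasitraces on unital exact $C^*$-algebras are linear. According to the recent
preprint \cite{OA}, which we do not use, non-linear $2$-quasitraces exist.

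Here we show that $2$-quasitraces are the only obstruction, provided that $A$ has
no irreducible representations of dimension one or two. This covers all simple
unital $C^*$-algebras other than $\mathbb C$ and $M_2(\mathbb C)$. Neither
dimension can be allowed in general (Remark~\ref{sharp}).

Our use of the Gleason theorem follows the work of Ayupov and Kudaybergenov \cite{AK} on $2$-local
derivations. They use the Gleason theorem for signed measures to pass from
linearity on abelian subalgebras to additivity, subtract the linear map so
obtained, and show that the remainder vanishes on corners and therefore
everywhere. Our algebras may have no non-trivial projections, so we apply the
Gleason theorem inside cones over $M_3(\mathbb C)$. The main difficulty is to show
that a \emph{signed} remainder which vanishes on the corners of such cones is
zero. We overcome it by a Hahn decomposition in $\ell^\infty(A)$, which also gives
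a Jordan decomposition of unitarily invariant functionals. Elements at which a
signed measure nearly attains its supremum were already used by Bunce and Wright
for von Neumann algebras, and Lemma~\ref{holder} adapts the method of isoclinic
projections from \cite{Ch,Ye}.

\section{Main result}

\begin{thm}\label{main}
Let $A$ be a unital $C^*$-algebra with no irreducible representation of dimension
one or two. Then every quasi-linear functional $\mu$ on $A$ has the form
$$\mu=\psi+\tau_1-\tau_2,$$
where $\psi$ is a bounded linear functional and $\tau_1,\tau_2$ are
$2$-quasitraces.
\end{thm}

\begin{cor}
Let $A$ be as in Theorem~\ref{main}. Every quasi-linear map from $A_{sa}$ into a
Banach space is Lipschitz, and is linear on each exact $C^*$-subalgebra of $A$.
All such maps are linear if and only if all $2$-quasitraces on $A$ are linear. In
particular, this is so if $A$ is exact.
\end{cor}

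\begin{proof}
Compose the map with bounded real-linear functionals and apply the theorem.
Since $2$-quasitraces preserve order \cite{BH}, they are Lipschitz, and the
uniform boundedness principle gives the first assertion. The assertions on exact
algebras follow from Haagerup's theorem. The equivalence is immediate.
\end{proof}

We prepare the proof of the theorem by a series of lemmata. Until further notice
$A$ is any unital $C^*$-algebra. Let $G=G(A)$ and $U(A)$ be the \emph{identity
components} of its invertible and unitary groups. For a unitary $u$ put
$\mu_u(x)=\mu(uxu^*)$. We write $\her(x)=\overline{xAx}$ for $x\ge0$, and
$C^1=C+\mathbb C1$ for a $C^*$-subalgebra $C$. The function $h_\delta$ is $0$ on
$[0,\delta]$, is $1$ on $[2\delta,\infty)$, and is affine in between. The notation
$x\ll b$ means that $0\le b\le1$ and $bx=x$. If a quasi-linear functional $\nu$ is
positive on a hereditary subalgebra containing $b$, then
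\begin{equation}\label{mono}
0\le\nu(x)\le\|x\|\,\nu(b)\qquad(0\le x\ll b),
\end{equation}
because $x$ and $b$ commute. For any quasi-linear $\nu$ and $x\ge0$ we have
$\nu((x-\eps)_+)\to\nu(x)$ as $\eps\to0$.

Cuntz subequivalence is denoted by $\precsim$. Recall from \cite[Section 2]{Ror}
that if $x\precsim y$ and $\eps>0$, then for every $y'\ge0$ close enough to $y$
there is $c$ with $(x-\eps)_+=c^*y'c$. We also need a finer transitive relation on
$A_+$. Write $x\prec y$ if $x$ lies in the closure of $\{vyv^*:v\in G\}$. The set
$\overline G$ is closed under products and adjoints, and it contains all positive
and all square-zero elements. This gives the following facts.
\begin{enumerate}
\item[(F1)] If $0\le x\in\her(y)$, then $x\prec y$; conjugate $y$ by
$x^{1/2}(y+\eps)^{-1/2}$. If $w\in\overline G$, then $wyw^*\prec y$ and
$w^*w\prec(w^*w)^2\prec ww^*$.
\item[(F2)] If $y\ge0$ and $z^2=yz=0$, then $y+z^*z\prec y+zz^*$. Indeed,
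$z(y^{1/2}+\eps)^{-1}$ has square zero, so $w=y^{1/2}+z\in\overline G$, while
$w^*w=y+z^*z$ and $ww^*\le2(y+zz^*)$.
\item[(F3)] Every positive element of the closed ideal generated by
$S\subseteq A_+$ is a limit of finite sums of elements $vdv^*$ with $v\in G$,
$d\in S$. Indeed, each $a\in A$ equals $v-t1$ with $v\in G$, $t>0$, and then
$ada^*\prec vdv^*+t^2d$ by (F1).
\end{enumerate}

The first two lemmata turn approximate relations into exact ones. They are needed
because our functionals are not known to be continuous.

\begin{lem}\label{tri}
Let $0\le b\le1$ and $v\in G$. There are $u\in U(A)$ and a continuous
$g:[0,1]\to[0,1]$ with $g(0)=0$ such that $vk\ll ug(b)u^*$ for all $k\ll b$. If
$\|v-1\|\le1/100$ and $v-1,b$ belong to a $C^*$-subalgebra $C$, one can take
$u\in1+C$ with $\|u-1\|<1$.
\end{lem}

\begin{proof}
First let $\|v-1\|\le1/100$ and $0\le e\le1$. Put
$$\Psi(X)=\exp(-X)v-1+X,\qquad \Phi(X)=(1-e)\Psi(X)e-e\Psi(X)^*(1-e).$$
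On the set of skew-adjoint $X$ with $\|X\|\le1/10$ the map $\Phi$ has Lipschitz
constant at most $1/4$, and $\|\Phi(0)\|\le1/50$. So it has a fixed point $X$
there, which lies in $C$ if $v-1$ and $e$ do. Put $u=\exp X$. If $ek=k$ and
$le=0$, then $lk=0$ and $lXk=l\Psi(X)k$, whence $lu^*vk=0$.

In general write $v=v_n\cdots v_1$ with $\|v_j-1\|\le1/100$. Choose continuous
$g_0,\dots,g_n:[0,1]\to[0,1]$ with $g_j(0)=0$, $g_j(1)=1$ and $g_{j+1}g_j=g_j$.
We construct $u_j\in U(A)$ such that $u_j^*v_j\cdots v_1k\ll g_j(b)$ for all
$k\ll b$, starting from $u_0=1$. Given $u_j$, apply the first paragraph to
$u_j^*v_{j+1}u_j$, $e=g_j(b)$ and $l=1-g_{j+1}(b)$, and put $u_{j+1}=u_ju$. Then
$u_n$ and $g_n$ are as required.
\end{proof}

\begin{lem}\label{exact}
Given $x\ge0$ and $\eps>0$, there is $\gamma>0$ with the following property. If
$y\ge0$ and $\|x-vyv^*\|<\gamma$ for some $v\in G$, then
$$(x-\eps)_+\ll uh_\delta(y)u^*$$
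for some $u\in U(A)$ and $\delta>0$. If $x\in\her(y)$, the same conclusion holds
with $u\in1+\her(y)$ and $\|u-1\|<1$.
\end{lem}

\begin{proof}
Put $e=h_{\eps/2}(x)$. In the first case let $f=h_{\eps/4}(v(y-\eta)_+v^*)$. In
the second case let $v=1$ and $f=h_\eta(y)$. For small $\gamma$ and $\eta$ we have
$\|fe-e\|<1/200$. The element $w=1-e+fe$ satisfies $w(x-\eps)_+=f(x-\eps)_+$.
Hence $(x-\eps)_+=w^{-1}vk$ with $k\in\overline{(y-\eta)_+A}$. Apply
Lemma~\ref{tri} to $w^{-1}v$ and $b=h_{\eta/2}(y)$, and take $\delta=\eta/4$.
\end{proof}

In Lemmata \ref{pos}--\ref{jordan}, $\nu$ is a quasi-linear functional on $A$. For
a hereditary subalgebra $C$ put
$$N(C)=\{y\in C_+:\ \nu(x)=0\text{ whenever }x\prec y\text{ in }C^1\}.$$
Clearly $N(A)\cap C\subseteq N(C)$. By Lemma~\ref{exact} the set $N(C)$ is closed,
and $y\in N(C)$ if and only if $\nu$ vanishes on $u\her(y)u^*$ for all
$u\in U(C^1)$. If $\nu$ is positive on $C$, then \eqref{mono} gives, for
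$y\in C_+$,
\begin{equation}\label{crit}
y\in N(C)\iff\nu(uh_\delta(y)u^*)=0\ \text{ for all }u\in U(C^1),\ \delta>0.
\end{equation}
In that case $N(C)$ is closed under orthogonal sums.

Call a square-zero element $w$ \emph{negligible} if every irreducible
representation of $A$ which is non-zero on $w$ is non-zero on
$N(A)\cap\her(w^*w)$.

\begin{lem}\label{pos}
Suppose that $\nu$ is positive on a hereditary subalgebra $C$, and that all
square-zero elements of $C$ are negligible. Then $\nu$ vanishes on the closed
ideal of $C$ generated by its commutators.
\end{lem}

\begin{proof}
By Zorn's lemma there is a closed ideal $I$ of $C$ which is maximal among those on
which $\nu$ vanishes. Indeed, if $x\ge0$ lies in the closure of the union of a
chain of ideals, then each $(x-\eps)_+$ lies in one of them. Suppose that $C/I$ is
not abelian. Then $C\setminus I$ contains a square-zero element $w$, and the
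hypothesis gives $c\in N(C)\cap\her(w^*w)$ with $c\notin I$. Since $cw=0$ and
$c\in\her(w^*w)$, the image of $c$ in a non-zero quotient of $C^1$ is never
invertible. Let $J$ be the closed ideal of $C$ generated by $I$ and $c$. We obtain
a contradiction by showing that $J_+\subseteq N(C)$.

\emph{Step 1. Let $x\in J_+$ and $0\le b\in C^1$. If $xb=0$, and $I$ and $b$
generate $C^1$ as an ideal, then $x\in N(C)$.}

The elements $t=bvcv^*b$, $v\in G(C^1)$, lie in $N(C)$. An irreducible
representation of $C^1$ which kills $I$ and all these elements does not kill $b$.
So it kills $c$, because $G(C^1)$ spans $C^1$. Thus $x$ belongs to the closed
ideal generated by $I$ and the elements $t$. Consequently $x^3$ is a limit of sums
$$xkx+\sum_{j=1}^nz_j^*z_j,\qquad k\in I_+,\quad z_j=t_j^{1/2}a_jx,\quad
a_j\in C^1.$$
Each partial sum $y$ lies in $\her(x)$, so $z_j^2=yz_j=0$. Also $xkx$ and
$z_jz_j^*$ lie in $N(C)$. By (F2) and induction the whole sum lies in $N(C)$.
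Hence so do $x^3$ and $x$.

\emph{Step 2.} Let $a\in J_+$ and $\eps>0$. For some $\eta>0$ the element
$(a-\eps)_+$ lies in the closed ideal generated by $I$ and $(c-\eta)_+$. Let $a'$
be a positive multiple of $(a-\eps)_+$ with $\|a'\|\le\eta$, and put $x=c+a'$.
Suppose that an irreducible representation $\rho$ of $C^1/I$ sends $x$ to a scalar
$t$. The spectrum of $\rho(c)$ lies in $[t-\eta,t]$ and contains $0$. Hence
$\|\rho(c)\|\le\eta$, so $\rho(a')=0$ and $\rho(c)=t$. Therefore $t=0$.

It follows that, for each $t>0$, the ideal generated by $I$ and $x-t$ is $C^1$.
The same is then true of $I$ and $(|x-t|-\delta)_+$ for some $0<\delta<t$. By
Step 1, $f(x)\in N(C)$ for every continuous $f\ge0$ supported in
$[t-\delta,t+\delta]$. A partition of unity and \eqref{crit} give $x\in N(C)$.
Since $(a-\eps)_+\in\her(x)$ and $\eps$ is arbitrary, $a\in N(C)$.
\end{proof}

We now drop positivity. Put $\alpha(\nu)=\sup\{\nu(x):0\le x\le1\}$, and call a
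positive contraction a \emph{maximizer} if the supremum is attained at it. If $b$
is a maximizer and $0\le y\le1$, then comparison with $b-y$ and $b+y$ shows that
\begin{equation}\label{hahn}
y\ll b\ \Rightarrow\ \nu(y)\ge0,\qquad\qquad yb=0\ \Rightarrow\ \nu(y)\le0.
\end{equation}
Let $a$ be a maximizer, and let $m$ be the signed measure on $[0,1]$ with
$\nu(f(a))=\int f\,dm$. Then $\int t\,dm=\alpha(\nu)\ge m_+([0,1])$, so $m_+$ is
concentrated at $1$ and $m_-$ at $0$. Hence $f(a)$ is a maximizer for every
continuous $f:[0,1]\to[0,1]$ with $f(0)=0$ and $f(1)=1$. Put
\begin{equation}\label{PHR}
P=\her((a-\tfrac14)_+),\qquad H=\her((a-\tfrac34)_+),\qquad
R=\her((\tfrac12-a)_+).
\end{equation}
By \eqref{hahn}, $\nu$ is positive on $P\supseteq H$ and negative on $R$.

The algebra $P$ may have characters even if $A$ has none, so Lemma~\ref{pos} does
not dispose of it. The next lemma is the central step. It moves pieces of $H$ into
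$R$ without losing positivity.

\begin{lem}\label{key}
Suppose that $A$ has no characters and that $\nu$ has a maximizer $a$. If all
square-zero elements of $P$ and all elements of $\overline{RAH}$ are negligible,
then $\alpha(\nu)=0$.
\end{lem}

\begin{proof}
Consider the sets
\begin{align*}
L&=\{y\in H_+:\ \nu(x)=0\text{ for all }x\in H_+\text{ with }x\precsim y\},\\
Z&=\{z\in\overline{RAH}:\ zz^*\in N(A)\}.
\end{align*}
The set $L$ is closed, and $ZH\subseteq Z$. We claim that
\begin{equation}\label{absorb}
y+z^*z\in L\qquad(y\in L,\ z\in Z).
\end{equation}
If $x\in H_+$ and $x\precsim y+z^*z$, then $(x-\eps)_+=c^*yc+z'^*z'$ with
$c\in H$ and $z'=h_\delta(zz^*)zc$ for some $\delta>0$. Thus it is enough to prove
that $\nu(y+z^*z)=0$ when $r=zz^*$ satisfies $r\ll r'\ll r''$ for some
$r',r''\in R\cap N(A)$.

Choose a maximizer $b=f(a)$ which annihilates $R$ and acts as a unit on $H$. Since
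$\nu(r'')=0$, the element $b+r''$ is again a maximizer. By \eqref{hahn}, $\nu$ is
positive on the hereditary subalgebra on which $b+r''$ acts as a unit. This
subalgebra contains $r'$ and $C=\her((a-\frac34)_++r)$. Note that $b+r'$ acts as a
unit on $C$, and that $bCb\subseteq H$ and $r'Cr'\subseteq\her(r)$.

\emph{Step 1. If $y_1\in L$, $\eta>0$, and $u\in1+C$ is a unitary with
$\|u-1\|<1$, then $\nu(uh_\eta(y_1)u^*)=0$.}

Put $k=h_\eta(y_1)$ and $v=1+b(u-1)b\in G(H^1)$, so that $vk=buk$.
Lemma~\ref{tri}, applied in $H^1$ to $v$ and $h_{\eta/2}(y_1)$, gives $e\in H$ with
$buk\ll e$ and $e\precsim y_1$. Since $uk=buk+r'uk$ and $eb=e$, we get
$uku^*\ll e+r'$. By \eqref{mono},
$0\le\nu(uku^*)\le\nu(e)+\nu(r')=0$.

\emph{Step 2. If $x\in C_+$ and $x\precsim y$, then $\nu(x)=0$.}

Put $x_1=bxb\in L$ and $x_2=r'xr'\in N(A)$. These are orthogonal elements of $C$,
and $x\le2(x_1+x_2)$. The second part of Lemma~\ref{exact} gives
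$$(x-\eps)_+\ll uh_\eta(x_1)u^*+uh_\eta(x_2)u^*$$
with $u\in1+C$ and $\|u-1\|<1$. The functional $\nu$ vanishes on the first summand
by Step 1, and on the second because $x_2\in N(A)$. Now use \eqref{mono} and let
$\eps\to0$.

Step 2 shows that $y\in N(C)$, so the orthogonal sum $y+r$ lies in $N(C)$. Since
$z\in C$, (F2) gives $\nu(y+z^*z)=0$. This proves \eqref{absorb}.

Let $K$ be the closed ideal of $P$ generated by its commutators. By
Lemma~\ref{pos}, $(K\cap H)_+\subseteq L$. Let $\rho$ be an irreducible
representation of $A$ with $\rho(H)\ne0$. If $\rho(R)=0$, then
$\rho(a)\ge\frac12$ and $\rho(P)=\rho(A)$. This algebra is not abelian, so
$\rho(K)\ne0$ and $\rho(HKH)\ne0$. If $\rho(R)\ne0$, choose $z_0\in RAH$ with
$\rho(z_0)\ne0$, and then $c\in N(A)\cap\her(z_0^*z_0)$ with $\rho(c)\ne0$. The
element $z=z_0c^{1/2}$ satisfies $\rho(z)\ne0$ and $zz^*\prec c$, so $z\in Z$.

Thus $K\cap H$ and the elements $z^*z$, $z\in Z$, generate $H$ as a closed ideal.
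Every element of $H_+$ is therefore a limit of sums $k+\sum z_j^*z_j$ with
$k\in(K\cap H)_+$ and $z_j\in Z$. By \eqref{absorb}, $L=H_+$. Since $H$ contains a
maximizer, $\alpha(\nu)=0$.
\end{proof}

To obtain a maximizer we enlarge the algebra. Fix a free ultrafilter $\omega$ on
$\mathbb N$ and put
$$\tilde A=\ell^\infty(A),\qquad\tilde\nu((x_n))=\lim_\omega\nu(x_n).$$
Then $\tilde\nu$ is quasi-linear and agrees with $\nu$ on the constant sequences.
Moreover $\alpha(\tilde\nu)=\alpha(\nu)$, and $\tilde\nu$ has a maximizer. If $A$
has no characters, then neither has $\tilde A$, since it contains $A$ unitally.

\begin{lem}\label{unique}
If $A$ has no characters and $N(A)$ generates $A$ as an ideal, then $\nu=0$.
\end{lem}

\begin{proof}
We have $N(A)\subseteq N(\tilde A)$, as one checks coordinatewise. Let
$w\in\tilde A$ have square zero, and let $\rho$ be an irreducible representation
of $\tilde A$ with $\rho(w)\ne0$. There are $d\in N(A)$ and $v\in G(\tilde A)$
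such that $\rho$ does not kill $|w|vdv^*|w|$. By (F1) this element belongs to
$N(\tilde A)$. So $w$ is negligible, and Lemma~\ref{key} gives $\alpha(\nu)=0$.
The same argument applies to $-\nu$.
\end{proof}

In the next two lemmata $\nu$ is \emph{invariant}, that is, $\nu_u=\nu$ for all
$u\in U(A)$. Then
\begin{equation}\label{sq}
\nu(z^*z)=\nu(zz^*)\qquad\text{whenever }z^2=0.
\end{equation}
To see this, take $y=zf(z^*z)$, where $f$ is continuous and
$t^{1/2}f(t)=\pi/2$ for $t\ge\eps$. The unitary $\exp(y-y^*)$ conjugates
$(z^*z-\eps)_+$ to $(zz^*-\eps)_+$.

We use the following known facts, where
$d_\sigma(x)=\sup_\delta\sigma(h_\delta(x))$ for $x\ge0$.
\begin{enumerate}
\item[(Q1)] A bounded quasitrace $\sigma$ on a $C^*$-algebra, unital or not, is a
$2$-quasitrace if $d_\sigma$ is lower semicontinuous, monotone for $\precsim$ and
subadditive \cite[Sections II.2, II.3]{BH}, \cite[Proposition 2.24]{BK}. A
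$2$-quasitrace preserves order and satisfies
$\sigma(x+y)^{1/2}\le\sigma(x)^{1/2}+\sigma(y)^{1/2}$ for $x,y\ge0$
\cite{BH,Haa}.
\item[(Q2)] The map $\sigma\mapsto d_\sigma$ identifies the lower semicontinuous
$[0,\infty]$-valued $2$-quasitraces with the maps from the Cuntz semigroup
$\Cu(A)$ to $[0,\infty]$ which preserve zero, addition, order and suprema of
increasing sequences \cite[Proposition 4.2]{ERS}.
\item[(Q3)] If $\xi'$ is compactly contained in $\xi\le\eta_1+\eta_2$ in $\Cu(A)$,
then $\xi'\le\xi_1+\xi_2$ for some $\xi_i\le\xi,\eta_i$
\cite[Proposition 5.1.1]{Rob}.
\end{enumerate}

\begin{lem}\label{extend}
Let $\nu$ be invariant, let $w^2=0$, and suppose that $\nu$ is positive on
$\her(w^*w+ww^*)$. Then there is a $2$-quasitrace $\sigma$ on $A$ which agrees
with $\nu$ on $D=\her(w^*w)$ and satisfies
$\alpha(\nu-\sigma)\le\alpha(\nu)-\sigma(1)$.
\end{lem}

\begin{proof}
\emph{Step 1. Construction of $\sigma$.} Identify $\her(w^*w+ww^*)$ with $M_2(D)$.
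Applying \eqref{sq} to $e_{21}\otimes x$ and to $e_{21}\otimes|x^*|$, $x\in D$, we
see that $\nu|_D$ is a quasitrace. If $x\precsim y$ in $D$, then each
$h_\delta(x)$ equals $z^*z$ for some $z\in D$ with $zz^*\ll h_\eta(y)$, $\eta>0$.
So $d_\nu$ is monotone for $\precsim$ by \eqref{mono}. It is lower semicontinuous,
since also $d_\nu(x)=\sup_\eps d_\nu((x-\eps)_+)$. For $x,y\in D_+$, (F2) gives
$x+y\prec\diag(x,y)$ in $M_2(D)^1$. Hence $d_\nu(x+y)\le d_\nu(x)+d_\nu(y)$ by
Lemma~\ref{exact}, \eqref{mono} and invariance. By (Q1), $\nu|_D$ is a
$2$-quasitrace.

Regard $\Cu(D)$ as an ideal of $\Cu(A)$. The map
$$\eta\mapsto\sup\{d_\nu(\xi):\ \xi\in\Cu(D),\ \xi\le\eta\}$$
on $\Cu(A)$ is superadditive and preserves order and increasing suprema. By (Q3)
it is subadditive. So it equals $d_\sigma$ for a lower semicontinuous
$2$-quasitrace $\sigma$ on $A$ which extends $\nu|_D$. For the moment $\sigma$ may
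take the value $\infty$. By invariance, $\sigma=\nu$ on $uD_+u^*$ for all
$u\in U(A)$.

\emph{Step 2. If $b\ge0$ and $0\le t<d_\sigma(b)$, there is a positive contraction
$y\in\her(b)$ with $\nu(y)>t$.}

By the definition of $\sigma$ there is $x\in\her(b)_+$ in the ideal generated by
$D$ with $t<d_\sigma(x)<\infty$. Choose $\eps$ with $d_\sigma((x-\eps)_+)>t$, and
put $E=\her((x-\eps)_+)$. By (F3) there are $t_j=v_jd_jv_j^*$, with $v_j\in G$ and
$d_j\in D_+$, such that $\|h_{\eps/2}(x)-\sum_{j=1}^nt_j\|<\frac12$.

For a hereditary subalgebra $F\subseteq E$ let $m(F)<\infty$ be the supremum of
$\sigma$ over the positive contractions in $F$. Let $s(F)$ be the supremum over
those among them at which $\sigma$ and $\nu$ agree. Let $\beta\in[0,1]$ be the
infimum of $s(F)/m(F)$ over all $F$ with $m(F)>0$. Since $m(E)>t$, it suffices to
show that $\beta=1$.

Take positive contractions $y\ll y'$ in $F$. Then
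$\sum_jy^{1/2}t_jy^{1/2}\ge y/2$. By (Q1) one of the summands, say $r$, satisfies
$\sigma(r)\ge\sigma(y)/(2n^2)$. As $\|r\|\le2$, we get
$d_\sigma(r)\ge\sigma(y)/(4n^2)$. Since $r\prec d_j$, Lemma~\ref{exact} shows that
$\sigma$ and $\nu$ agree at $h_{2\delta}(r)$. This element is orthogonal to
$\her(y'-h_\delta(r))$, and so
$$s(F)\ge\sigma(h_{2\delta}(r))+\beta\bigl(\sigma(y')-\sigma(h_\delta(r))\bigr).$$
Letting $\delta\to0$ gives $s(F)\ge\bigl(\beta+(1-\beta)/(4n^2)\bigr)\sigma(y)$.
Here $\sigma(y)$ can be arbitrarily close to $m(F)$. Thus
$\beta\ge\beta+(1-\beta)/(4n^2)$, that is, $\beta=1$.

\emph{Step 3.} Let $y\ll y'$ be positive contractions in $A$. Then $y$ is
orthogonal to $\her(1-y')$, so Step 2 yields
\begin{equation}\label{fill}
\nu(y)+d_\sigma(1-y')\le\alpha(\nu).
\end{equation}
The case $y=y'=0$ shows that $\sigma(1)<\infty$. Given $0\le x\le1$, put
$y_k=\min\{1,(nx-k)_+\}$ for $-1\le k<n$. Then $y_{-1}=1$, $y_k\ll y_{k-1}$ and
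$x=\frac1n\sum_{k=0}^{n-1}y_k$. Averaging \eqref{fill} over the pairs
$(y_k,y_{k-1})$ we obtain
$$\nu(x)+\sigma(1)-\sigma(x)\le\alpha(\nu)+\sigma(1)/n.$$
It remains to let $n\to\infty$.
\end{proof}

\begin{lem}\label{jordan}
If $A$ has no characters and $\nu$ is invariant, then $\nu$ is a difference of two
$2$-quasitraces.
\end{lem}

\begin{proof}
We first find a $2$-quasitrace $\tau$ with $\tau(1)=\alpha(\nu)$ and $\nu\le\tau$
on $A_+$. The functional $\tilde\nu$ is invariant, so we may pass to $\tilde A$ and
assume that $\nu$ has a maximizer $a$. Let $S$ be the set of $2$-quasitraces $\tau$
with $\alpha(\nu-\tau)\le\alpha(\nu)-\tau(1)$. It contains $0$, and it is compact
under pointwise convergence because $\tau(1)\le\alpha(\nu)$ on $S$. Choose
$\tau\in S$ with $\tau(1)$ largest, and put $\nu'=\nu-\tau$. Since
$\nu'(a)\ge\alpha(\nu)-\tau(1)$, the element $a$ is a maximizer for $\nu'$, and
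$\alpha(\nu')=\alpha(\nu)-\tau(1)$.

We check the hypotheses of Lemma~\ref{key} for $\nu'$. Let $w\in P$ have square
zero, and let $\sigma$ be given by Lemma~\ref{extend} for $\nu'$ and $w$. Then
$\tau+\sigma\in S$, so $\sigma=0$. Thus $\nu'$ vanishes on $\her(w^*w)$, and $w$
is negligible by invariance. Next let $z\in\overline{RAH}$. Each positive element
of $\her(z^*z)$ equals $z_1^*z_1$ for some $z_1\in\overline{RAH}$, and \eqref{sq}
gives $0\le\nu'(z_1^*z_1)=\nu'(z_1z_1^*)\le0$. So $z$ is negligible too. Hence
$\alpha(\nu')=0$, and $\tau$ has the two required properties.

Now apply this result to the positive invariant functional $\tau-\nu$, for which
$\alpha(\tau-\nu)=(\tau-\nu)(1)$. We obtain a $2$-quasitrace $\tau'$ such that
$\tau'-(\tau-\nu)$ is positive and vanishes at $1$. By \eqref{mono} it is zero, so
$\nu=\tau-\tau'$.
\end{proof}

\begin{lem}\label{fixed}
Let $A$ have no characters, and let $\mu$ be a quasi-linear functional such that
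$\mu_u-\mu$ is linear for all $u\in U(A)$. Then $\mu$ has the form stated in
Theorem~\ref{main}.
\end{lem}

\begin{proof}
Regard $\mu_u-\mu$ as an element of $A^*$. The formula
$\psi\mapsto\psi_u-(\mu_u-\mu)$ defines a right action of $U(A)$ on $A^*$ by
affine isometries, and the orbit of $0$ is bounded. By the theorem of Bader,
Gelander and Monod \cite[Theorem A]{BGM}, a group of affine isometries of the
predual of a von Neumann algebra which has a bounded orbit has a fixed point. If
$\psi$ is the hermitian part of a fixed point, then $\mu-\psi$ is invariant, and
Lemma~\ref{jordan} applies.
\end{proof}

In the next three lemmata $B$ is a unital $C^*$-algebra, and $\mu$ is a
quasi-linear functional on $M=M_3(\mathbb C)\otimes B$. For $d\in B_{sa}$ and a
unitary $W\in M$, the map $p\mapsto\mu_W(p\otimes d)$ is a bounded signed measure
on the projections of $M_3(\mathbb C)$. By the Gleason theorem for signed measures
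\cite{Gl,BW92} it extends to a linear functional. Hence
\begin{equation}\label{gleason}
y\mapsto\mu_W(y\otimes d)\ \text{ is linear on }M_3(\mathbb C)_{sa}.
\end{equation}

\begin{lem}\label{holder}
There is an absolute constant $C_0$ such that
$$|\mu_V(y\otimes d)-\mu_W(y\otimes d)|\le C_0\|\mu\|\,\|y\|\,\|d\|\,\|V-W\|^{1/2}$$
for all unitaries $V,W\in M$, all $y\in M_3(\mathbb C)_{sa}$ and all
$d\in B_{sa}$.
\end{lem}

\begin{proof}
We may assume that $W=1$, $y=e_{11}$ and $\|\mu\|,\|d\|\le1$. For a column
$z\in B^3$ put $F(z)=\mu(zdz^*)$. By \eqref{gleason},
\begin{equation}\label{link}
|F(T\xi)-F(T\eta)|\le2\|\xi-\eta\|
\end{equation}
for unitaries $T\in M$ and unit vectors $\xi,\eta\in\mathbb C^3$. Observe that a
rectangular isometry $S$ over $B$ at a small distance $\delta$ from a scalar
isometry $S_0$ equals $TS_0$ for a unitary $T=1+O(\delta)$. One can take for $T$
the unitary part of $SS_0^*+(1-SS^*)(1-S_0S_0^*)$.

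Let $\kappa>0$ be a small absolute constant, and define $t$ by
$\|V-1\|=\kappa t^2$. We may assume that $0<t\le\frac12$. Put $c=(1-t^2)^{1/2}$
and $w=V(ce_1+te_2)$. Write $w=\binom{w_1}{w'}$ with $w'\in B^2$. Then
$w_1=c+O(\kappa t^2)$, and $w'=tmb$, where $b=|w'|/t=1+O(\kappa)$ and $m$ is the
first column of a unitary $(m,m')=1+O(\kappa)$ in $M_2(B)$. Put
$$a=ct^{-2}b^{-1}(c-w_1^*)=O(\kappa),\qquad n=ma+m'(1-a^*a)^{1/2},\qquad
r=\binom{c}{tn}.$$
Then $n^*n=r^*r=1$, $r=ce_1+te_3+O(\kappa t)$, and $w^*r=cw_1^*+t^2ba=c^2$. So
$r'=(1-c^4)^{-1/2}(r-c^2w)$ is an isometric column orthogonal to $w$. The
isometries $\bigl(e_1,\binom0n\bigr)$ and $(w,r')$ are within $O(\kappa)$ of
scalar isometries, and therefore extend to unitaries. Applying \eqref{link} to
these two unitaries and to $V$, we find that each of the differences
$$F(e_1)-F(r),\qquad F(r)-F(w),\qquad F(w)-F(Ve_1)$$
is $O(t)$.
\end{proof}

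For $y\in B$ put $X_y=e_{21}\otimes y-e_{12}\otimes y^*$ and
$Y_y=e_{21}\otimes y+e_{12}\otimes y^*$.

\begin{lem}\label{off}
On the set of products $y=uh$, with $u\in B$ unitary and $h\in B_{sa}$, the
function $\mu(Y_y)$ agrees with a real-linear functional on $B$. Consequently,
$d\mapsto\mu(y\otimes d)$ is linear on $B_{sa}$ for every
$y\in M_3(\mathbb C)_{sa}$ of trace zero.
\end{lem}

\begin{proof}
For $h\in B_{sa}$ let
$$p(h)=\exp(X_h)\,e_{11}\exp(-X_h)
=e_{11}\otimes\cos^2h+e_{22}\otimes\sin^2h+Y_{\sin h\cos h}.$$
By \eqref{gleason} there is a linear functional $\Lambda$ on
$M_3(\mathbb C)\otimes C^*(1,h)$, of norm $O(\|\mu\|)$, which agrees with $\mu$ on
tensor products of self-adjoint elements. We first show that
$\mu(p(h))=\Lambda(p(h))$.

Take a partition of unity $(f_k)_{k\in\mathbb Z}$ on $\mathbb R$, with $f_k$
supported within $2\delta/3$ of $k\delta$. Let $f$ be the sum of the $f_k$ over all
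$k$ of one parity. Choose a continuous $g$ with $|g(t)-t|\le\delta$ which equals
$k\delta$ on the support of each of these $f_k$. Then $p(g(h))f(h)$ is an
orthogonal sum of elementary tensors, so $\mu$ and $\Lambda$ agree on it. By
Lemma~\ref{holder} with $d=f(h)$, their values at $p(h)f(h)$ differ by
$O(\delta^{1/2})$. Add the results for the two parities and let $\delta\to0$.

It follows that $\mu(p(th))=\mu(e_{11})+t\mu(Y_h)+O(t^2)$. Put
$F(W)=\mu_W(e_{11})$, and apply this to $\mu_{W\diag(1,u,1)}$. For $y=uh$ we get,
uniformly in the unitary $W$,
\begin{equation}\label{der}
F(W\exp(tX_y))=F(W)+t\mu_W(Y_y)+O(t^2).
\end{equation}
Suppose that $y_j=u_jh_j$ and $y_1+\dots+y_n=0$. The product
$$S(t)=\exp(tX_{y_1})\cdots\exp(tX_{y_n})\exp(tX_{y_n})\cdots\exp(tX_{y_1})$$
satisfies $S(t)S(-t)=1$ and $S'(0)=0$, so $S(t)=1+O(t^3)$. By Lemma~\ref{holder},
$F(S(t))-F(1)=O(t^{3/2})$ for small $t>0$. On the other hand, all partial products
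are $1+O(t)$. So \eqref{der} and Lemma~\ref{holder} give
$$F(S(t))-F(1)=2t\sum_j\mu(Y_{y_j})+O(t^{3/2}).$$
Thus $\sum_j\mu(Y_{y_j})=0$, which proves the first assertion. The second follows
from the first, applied to $\mu_W$ for scalar unitaries $W$, together with
\eqref{gleason}. Indeed, the unitary conjugates of $e_{12}+e_{21}$ span the
self-adjoint matrices of trace zero.
\end{proof}

\begin{lem}\label{matrix}
\begin{enumerate}
\item[(i)] If $\mu$ is linear on $e_{11}\otimes B$, then it is linear on $M$.
\item[(ii)] Theorem~\ref{main} holds for $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p_1,\dots,p_9$ be rank one projections forming a basis of
$M_3(\mathbb C)_{sa}$. By the inverse function theorem the products
$\prod_k\exp(ip_k\otimes h_k)$, $h_k\in B_{sa}$, fill a neighbourhood of $1$ in
$U(M)$. Hence every element of $U(M)$ is a product of scalar unitaries and
unitaries $\diag(u,1,1)$.

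(i) By \eqref{gleason} and Lemma~\ref{off}, $\mu(y\otimes d)$ is bilinear. After
subtracting a bounded linear functional, we may assume that it is identically
zero. This property passes from $\mu$ to $\mu_W$ if $W$ is scalar. It also passes
to $\mu_W$ for $W=\diag(u,1,1)$. Indeed, the real-linear functional in
Lemma~\ref{off} vanishes on $B_{sa}$ and on $iB_{sa}$, so it is zero. For
$d\in B_{sa}$ and $\zeta\in\{1,i\}$ this gives
$\mu_W(Y_{\zeta d})=\mu(Y_{\zeta u^*\cdot udu^*})=0$. The same argument works for
the indices $1,3$ in place of $1,2$, the other entries are clear, and
\eqref{gleason} completes the check. Therefore $\mu_W(e_{11}\otimes d)=0$ for all
$W\in U(M)$ and $d\in B_{sa}$. So $e_{11}\in N(M)$, and $\mu=0$ by
Lemma~\ref{unique}.

(ii) For any unitary $V$ and either kind of generator $W$, the functional
$\mu_{VW}-\mu_V$ is linear on $e_{11}\otimes B$. For scalar $W$ this is
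Lemma~\ref{off}. For $W=\diag(u,1,1)$ it follows from the same lemma, because the
functional vanishes on $e_{22}\otimes B$. By (i), $\mu_W-\mu$ is linear for all
$W\in U(M)$, and Lemma~\ref{fixed} applies.
\end{proof}

From now on $A$ is as in Theorem~\ref{main}. A \emph{cone} is a $*$-homomorphism
$\theta:C_0((0,1])\otimes M_3(\mathbb C)\to A$. With $\iota(t)=t$, put
$s_j=\theta(\iota\otimes e_{j1})$ and $E=\theta(\iota\otimes1)$. Let $D_\theta$ and
$H_\theta$ be the hereditary subalgebras on which $s_1$, respectively $E$, acts as
a unit. Then $s_i^*s_jx=\delta_{ij}x$ for $x\in D_\theta$. The canonical
isomorphism $\her(E)\cong M_3(\her(s_1))$ takes $E$ to $1\otimes s_1$ and
$H_\theta$ to $M_3(D_\theta)$. If $\mu$ is quasi-linear on $A$, then
$y\mapsto\mu((1\otimes s_1)y)$ is a quasi-linear functional on $M_3(D_\theta^1)$
which extends $\mu|_{H_\theta}$. So Lemma~\ref{matrix} has two consequences.
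\begin{enumerate}
\item[(C1)] If $\mu$ is linear on $D_\theta$, then it is linear on $H_\theta$.
\item[(C2)] There is a linear functional $\psi$ on $H_\theta$ such that
$\mu(zz^*)-\mu(z^*z)=\psi(zz^*-z^*z)$ for all $z\in H_\theta$.
\end{enumerate}
A cone can be conjugated by a unitary, and reparametrized by a continuous
$g:[0,1]\to[0,1]$ with $g(0)=0$. Thus Lemma~\ref{tri} gives a third property.
\begin{enumerate}
\item[(C3)] For $v\in G$ there are cones $\theta',\theta''$ with
$vH_\theta v^*\subseteq H_{\theta'}$ and $vD_\theta v^*\subseteq D_{\theta''}$.
\end{enumerate}

Call $d\ge0$ \emph{small} if $d\in D_\theta$ for some cone $\theta$. By Kadison's
transitivity theorem and the projectivity of $C_0((0,1])\otimes M_3(\mathbb C)$
\cite{Lor}, each irreducible representation of $A$ is non-zero on some cone. It is
then non-zero on one of the small elements $(s_1-\eps)_+$. So the small elements
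generate $A$ as an ideal. By (F3) and (C3) some finite sum $s$ of small elements is
invertible. Conjugating by $s^{-1/2}$ we obtain
\begin{equation}\label{part}
1=d_1+\dots+d_n\qquad\text{with all }d_k\text{ small}.
\end{equation}

\begin{lem}\label{glue}
A quasi-linear functional $\lambda$ on $A$ which is linear on every $D_\theta$ is
linear.
\end{lem}

\begin{proof}
\emph{Step 1. For each small $d$ there is a hermitian form $q_d$ on $A$, linear in
the first variable, with $q_d(v,v)=\lambda(vdv^*)$ for all $v\in G$.}

Let $d\in D_\theta$, $F(v)=\lambda(vdv^*)$ and $v_0\in G$. For $(v,w)$ near
$(v_0,v_0s_2)$ the element
$$v'=v_0+(v-v_0)s_1s_1^*+(w-v_0s_2)s_2^*$$
lies in $G$, and $v'(s_1+ts_2)d^{1/2}=(v+tw)d^{1/2}$ for real $t$. By (C3) and
(C1), $\lambda$ is linear on $v'H_\theta v'^*$. So $F(v+tw)$ is a polynomial of
degree at most two in $t$.

Let $L$ be a finite-dimensional real subspace of $A$ containing $v_0$ and
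$v_0s_2$. It has a basis of vectors near $v_0s_2$. Near $v_0$, the function $F|_L$
is a polynomial of degree at most two in each coordinate, hence a polynomial. Its
total degree is at most two, since this is so along an open set of directions.
Thus, on the intersection of $G$ with any finite-dimensional real subspace, $F$ is
locally a polynomial of degree at most two. By homogeneity, the germs of these
polynomials at $1$ define a real quadratic form $q$ on $A$. Every point of $G$ is
joined to $1$ by a polygonal path in $G$, so $F=q$ on $G$. Since $F(iv)=F(v)$, the
form $q$ comes from a hermitian form $q_d$.

\emph{Step 2. Properties of the forms.} For $\|w\|<1$ we have
$2q(w)=F(1+w)+F(1-w)-2F(1)$. Hence $\|q_d\|=O(\|\lambda\|\,\|d\|)$, with an
absolute constant. By uniqueness,
\begin{equation}\label{cov}
q_{vdv^*}(a,b)=q_d(av,bv)\qquad(v\in G,\ a,b\in A).
\end{equation}
By (C3) the map $d\mapsto q_d$ is additive on $(D_\theta)_+$. So it extends to a
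linear map on $D_\theta$, with a bound of the same kind. Polarizing \eqref{cov} in
$v\in D_\theta^1$ near $1$, we get
\begin{equation}\label{bal}
q_{mdm'^*}(a,b)=q_d(am,bm')\qquad(d\in D_\theta,\ m,m'\in D_\theta^1).
\end{equation}

Next, if small elements $x_n$ converge to a small element $x$, then
$q_{x_n}\to q_x$. Indeed, put $x'=(x-\eps)_+$, $e=h_{\eps/2}(x)$ and
$w_n=1-e+h_{\eps/4}(x_n)e$. Then $w_n\to1$ and $x_n'=w_nx'w_n^*\in\her(x_n)$. By
\eqref{cov}, $q_{x'_n}\to q_{x'}$. By linearity on $\her(x)$ and on $\her(x_n)$,
both $\|q_x-q_{x'}\|$ and $\limsup\|q_{x_n}-q_{x'_n}\|$ are $O(\eps)$.

\emph{Step 3. If $d$ and $d'$ are small, then $q_{d'}(d,1)=q_d(1,d')$.}

The small elements $(d+\frac1n)d'(d+\frac1n)$ converge to the small element
$dd'd\in\her(d)$. So $q_{dd'd}(1,b)=q_{d'}(d,bd)$ by \eqref{cov} and continuity. By
\eqref{bal}, also
$q_{dd'd}(1,b)=q_{d^{1/2}}(1,bdd'd^{1/2})=q_d(1,bdd')$. Hence
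$$q_{d'}(d,bd)=q_d(1,bdd')\qquad(b\in A).$$
Put $y=d'^{1/2}$, $m=ydy$ and $e_n=m(m+\frac1n)^{-1}$, and take
$b=y(m+\frac1n)^{-1}y$. Then $bdy=ye_n$, and by \eqref{bal} the last identity
becomes
$$q_y(dye_n,1)=q_{d^{1/2}}(1,ye_nyd^{1/2}).$$
We have $dye_n\to dy$ and $e_nyd^{1/2}\to yd^{1/2}$. Passing to the limit and
using \eqref{bal} again proves the assertion.

\emph{Step 4.} With $d_k$ as in \eqref{part}, define a bounded linear functional
by $\psi(x)=\sum_kq_{d_k}(x,1)$. For every small $d$, Step 3 gives
$$\psi(d)=\sum_kq_d(1,d_k)=q_d(1,1)=\lambda(d).$$
So, for $\nu=\lambda-\operatorname{Re}\psi$, all small elements belong to $N(A)$.
By Lemma~\ref{unique}, $\nu=0$.
\end{proof}

\begin{rem}\label{sharp}
A two-dimensional irreducible representation lets one pull back a discontinuous
quasi-linear functional from $M_2(\mathbb C)$, and then the conclusion of
Theorem~\ref{main} fails. It can also fail because of characters alone. Let $A_0$
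be the AF-algebra of convergent sequences in $M_3(\mathbb C)$ whose limit has the
form $se_{11}+t(1-e_{11})$. For a self-adjoint $x=(x_n)$ with $s\ne t$, let
$p_n(x)$, for large $n$, be the spectral projection of $x_n$ for the eigenvalue
near $s$. Put $\mu(x)=s$ if $s\ne t$ and $p_n(x)=e_{11}$ eventually, and
$\mu(x)=t$ otherwise. Commuting elements have eventually the same $p_n$, so $\mu$
is a character on each abelian subalgebra. However, $\mu$ is not linear. It
vanishes on null sequences, equals $1$ at the constant sequence $e_{11}$, and
equals $0$ at any sequence of projections $p_n\ne e_{11}$ tending to $e_{11}$. All
$2$-quasitraces on $A_0$ are linear, and $A_0$ has no quotient $M_2(\mathbb C)$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta$ be a cone and $u$ a unitary with $\|u-1\|<1$. Put
$v=1+(u-1)s_1s_1^*\in G$. For $d\in(D_\theta)_+$ the element
$$z=ud^{1/2}s_2^*=v(d^{1/2}s_2^*)v^*$$
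belongs to $vH_\theta v^*$, and $zz^*=udu^*$, $z^*z=s_2ds_2^*$. By (C3) and (C2),
the map $d\mapsto\mu(udu^*)-\mu(s_2ds_2^*)$ is linear on $D_\theta$. Subtracting
the same map for $u=1$, we see that $\mu_u-\mu$ is linear on $D_\theta$. Since
$\theta$ is arbitrary, Lemma~\ref{glue} shows that $\mu_u-\mu$ is linear on $A$.
The unitaries with this property form a group, which therefore contains $U(A)$.
Lemma~\ref{fixed} now gives $\mu=\psi+\tau_1-\tau_2$.
\end{proof}

\end{document}
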